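\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{constants}{Constants}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\mathsf d}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\Cm}{C_{\rm mesh}}

\title[Degree-Independent Commuting Projections]{Degree-Independent Commuting Projections\\ and Mixed Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{65N30, 58A12, 46B70}
\keywords{finite element exterior calculus, commuting projection, $hp$ method, mixed boundary conditions}

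\begin{document}

\begin{abstract}
Finite element de~Rham complexes with partial boundary conditions are shown to admit local commuting projections whose $L^2$ bounds are independent of the polynomial degree. The result holds in every dimension, over weakly Lipschitz domains, and for variable degrees with bounded jumps between neighboring simplices. It extends the stability and eigenvalue theory of finite element exterior calculus to $p$ and $hp$ methods. In addition, we prove that degree-independent bounds are impossible in $L^p$ for $p\neq2$ in dimension at least two, and that the restriction on the jumps cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns commuting projections onto finite element spaces of high polynomial degree. Consider the Hodge Laplace equation over a domain $\Omega\subseteq\R^n$, with essential boundary conditions along a boundary part $\Gamma_T$ and natural ones elsewhere. Its mixed discretization replaces the Sobolev spaces $H\Lambda^k(\Omega,\Gamma_T)$ by spaces $\cP\Lambda^k(\cT,\cU)$ of piecewise polynomial forms. Here $\cT$ triangulates $\overline\Omega$ and the subcomplex $\cU$ triangulates $\overline{\Gamma_T}$. In finite element exterior calculus \cite{AFW1,AFW2}, the analysis of this method rests on $L^2$-bounded projections for which the diagram
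\begin{equation}\label{eq:diagram}
\begin{CD}
\cdots @>\dd>> H\Lambda^k(\Omega,\Gamma_T) @>\dd>> H\Lambda^{k+1}(\Omega,\Gamma_T) @>\dd>> \cdots\\
@. @V{\pi^k}VV @V{\pi^{k+1}}VV @.\\
\cdots @>\dd>> \cP\Lambda^k(\cT,\cU) @>\dd>> \cP\Lambda^{k+1}(\cT,\cU) @>\dd>> \cdots
\end{CD}
\end{equation}
commutes. Licht \cite[Theorem~1.1]{Licht} constructed such projections over weakly Lipschitz domains. They are not local, and their bound depends on the shape of the simplices, the geometry of $\Omega$ and $\Gamma_T$, and the polynomial degree. Because of the last dependence, the theory does not cover methods that converge by raising the degree.

Our main result removes the dependence on the degree and on the geometry, and it makes the projections local. We write $\omega_T$ for the union of the $n$-simplices that touch $T$.

\begin{theorem}\label{thm:main}
Let $\Omega\subseteq\R^n$ be a bounded weakly Lipschitz domain with an admissible boundary patch $\Gamma_T$, triangulated by $\cT$ and $\cU$. Let each $n$-simplex carry a polynomial de~Rham complex of Arnold--Falk--Winther type, and let $J$ be the largest difference between the degrees of two $n$-simplices that touch (see Section~\ref{sec:prelim}). Then there are linear projections $\pi^k$ from $L^2\Lambda^k(\Omega)$ onto $\cP\Lambda^k(\cT,\cU)$ such that \eqref{eq:diagram} commutes and
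\begin{equation}\label{eq:main}
\|\pi^ku\|_{L^2(T)}\le C\|u\|_{L^2(\omega_T)},\qquad u\in L^2\Lambda^k(\Omega),\quad T\in\cT^n .
\end{equation}
The constant $C$ depends only on $n$, the shape constant of $\cT$, and $J$.
\end{theorem}

The complexes in \cite{Licht} have $J=0$. For them, $C$ depends on the dimension and the shape constant alone.

For fixed degree, the projections of \cite{Licht} are bounded in every $L^p$, so one may ask whether Theorem~\ref{thm:main} holds for all exponents. One may also ask whether it holds for all distributions of degrees. Both answers are negative.

\begin{theorem}\label{thm:sharp}
\textup{(i)} Let $n\ge2$, $0\le k\le n$, and $p\in[1,\infty]$ with $p\ne2$. Fix $\cT$ and $\cU$. If $\pi_r$ is any projection from $L^p\Lambda^k(\Omega)$ onto $\cP_r\Lambda^k(\cT,\cU)$ or $\cP_r^-\Lambda^k(\cT,\cU)$, then its operator norm tends to infinity as $r\to\infty$.

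\textup{(ii)} On a square divided into four triangles, there is a sequence of degree distributions along which the $L^2$ operator norms of any commuting projections tend to infinity.
\end{theorem}

The construction has four stages. First, we extend piecewise polynomial forms from $\cT$ to the cone over $\cT$. The extension commutes with $\dd$, preserves every polynomial degree, and is a sum of local pieces. Second, we restrict it to the slice at height $t$. This smooths at scale $t$, however small, without leaving the finite element space. Third, a duality argument turns this family of smoothing operators into one commuting projection on each star of the mesh. Fourth, we assemble these projections and remove the excess degrees simplex by simplex. The third stage uses the Hahn--Banach theorem, so we obtain existence rather than a formula.

We now describe earlier work. Smoothed projections for non-mixed boundary conditions appear in \cite{AFW1,CW}. Local projections bounded in the graph norm are due to Falk and Winther \cite{FWlocal}, and local $L^2$-bounded ones to Arnold and Guzm\'an \cite{AG}. Ern, Guzm\'an, Potu, and Vohral\'ik \cite{EGPV} completed the latter analysis and included partial boundary conditions in three dimensions. In these works the degree enters the constants. The local projectors of \cite{EGSV,CV} are $L^2$-stable up to a term involving the divergence or the curl, and Demkowicz and Vohral\'ik \cite{DV} gave a degree-robust projector of this kind on $H(\operatorname{div})$. Discrete compactness for the $p$-version was studied in \cite{BCDDH} through projection-based interpolation. Scalar results related to our smoothing and degree reduction steps are found in \cite{KMR} and \cite{LZ}, respectively. To our knowledge, degree-independent $L^2$ bounds for commuting projections were not known on general simplicial meshes, even without locality or boundary conditions.

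The closest precursor of our method is the bubble transform of Falk and Winther \cite{FW1,FW2,FW3}, which was motivated in part by this problem; see also their extension operators \cite{FWblend}. The decomposition \eqref{eq:bubble} below is a version of their transform, and the use of affine averages and rational Whitney forms is theirs. We give a different derivation that includes partial boundary conditions and extends to the cone. Lemma~\ref{lem:hilbert} belongs to the theory of $K$-closed subcouples \cite{Pisier,Janson}; we include a proof but claim no novelty for it. The idea of deducing Theorem~\ref{thm:sharp}(i) from Fefferman's theorem by averaging and transference was used on the sphere by Marzo \cite{Marzo}.

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:chains} treats the local topology of the mesh. Section~\ref{sec:cone} constructs the extension. Section~\ref{sec:smooth} derives the smoothing operators and the local projections, and Section~\ref{sec:reduce} the degree reduction. Theorems~\ref{thm:main} and~\ref{thm:sharp} are proved in Sections~\ref{sec:proj} and~\ref{sec:sharp}. Section~\ref{sec:appl} gives applications.

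\section{Triangulations and Differential Forms}\label{sec:prelim}

In this section we collect the notation and the background results.

\subsection{Geometric Setting}
Weakly Lipschitz domains, admissible boundary partitions $(\Gamma_T,\Gamma_I,\Gamma_N)$, and the spaces $H\Lambda^k(\Omega,\Gamma_T)$ are defined as in \cite{Licht}. We need only two facts about them. First, $\overline\Omega$ is a topological $n$-manifold with boundary $\partial\Omega$, and $\overline{\Gamma_T}$ and $\overline{\Gamma_N}$ are $(n-1)$-manifolds that cover $\partial\Omega$ and meet in their common boundary $\Gamma_I$. Second, smooth forms on $\overline\Omega$ that vanish near $\Gamma_T$ are dense in $H\Lambda^k(\Omega,\Gamma_T)$ \cite[Lemma~1.2]{Licht}.

We identify a simplex with its set of vertices, write $x_v$ for the position of a vertex $v$, and write $\lambda_v$ for its barycentric coordinate. A \emph{triple} $(\cT,\cU,\cN)$ consists of a finite simplicial complex $\cT$ in $\R^n$, whose maximal simplices have dimension $n$, and two subcomplexes $\cU,\cN$ of lower dimension. We require that every facet lying in only one $n$-simplex belongs to $\cU\cup\cN$. The triangulations of $\overline\Omega$, $\overline{\Gamma_T}$, and $\overline{\Gamma_N}$ form a triple.

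We let $\cT^n$ be the set of $n$-simplices. For $f\in\cT$, we let $\omega_f$ be the union of those that meet $f$. The shape constant $\Cm$ is a number such that the diameters satisfy $h_T^n\le\Cm\operatorname{vol}(T)$ and $h_T\le\Cm h_{T'}$ whenever $T,T'\in\cT^n$ touch. It bounds the number of simplices at a vertex. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $n$ and $\Cm$.

\subsection{Polynomial Differential Forms}
Let $\kappa$ be the contraction with the radial vector field centered at any point. We recall from \cite[Section~3]{AFW1} that
\begin{equation}\label{eq:trimmed}
\cP_r^-\Lambda^k=\cP_{r-1}\Lambda^k+\kappa\cP_{r-1}\Lambda^{k+1}
=\{u\in\cP_r\Lambda^k:\kappa u\in\cP_r\Lambda^{k-1}\},\qquad r\ge1.
\end{equation}
The family $\cP_r^-$ is preserved by $\dd$, by $\kappa$, and by affine pullbacks. On $k$-forms with homogeneous coefficients of degree $s$ we have $\dd\kappa+\kappa\dd=s+k$. The space $\cP_1^-$ is spanned by the Whitney forms $\phi_e$ of the oriented simplices $e$.

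A complex of Arnold--Falk--Winther type on $T$ is given by integers $r_T^0,\dots,r_T^n\ge1$ with $r_T^{k-1}-r_T^k\in\{0,1\}$ and $r_T^n=r_T^{n-1}$. Its spaces are
\[
\cP\Lambda^k(T)=\cP^-_{r_T^k}\Lambda^k(T)+\dd\cP^-_{r_T^{k-1}}\Lambda^{k-1}(T),
\]
without the second summand for $k=0$. This is the trimmed space of degree $r_T^k$ if $r_T^k=r_T^{k-1}$, and the full space of that degree otherwise. We call $r_T^0$ the \emph{degree} of $T$.

Let $A^k(\cT,\cU)$ be the space of piecewise polynomial $k$-forms, of arbitrary degree, whose traces are single-valued on all simplices and vanish on $\cU$. Elementwise conditions define its subspaces $\cP\Lambda^k(\cT,\cU)$, $\cP_r\Lambda^k(\cT,\cU)$, and $\cP_r^-\Lambda^k(\cT,\cU)$. All operators will first be defined on $A^k(\cT,\cU)$, which suffices by the next lemma.

\begin{lemma}\label{lem:density}
Every member of $H\Lambda^k(\Omega,\Gamma_T)$ is a limit in the graph norm of members of $A^k(\cT,\cU)$. In particular, $A^k(\cT,\cU)$ is dense in $L^2\Lambda^k(\Omega)$.
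\end{lemma}

\begin{proof}
It suffices to approximate a smooth form $\sum u_I\dd x^I$ that vanishes near $\Gamma_T$. Replace each $u_I$ on each simplex by its Bernstein polynomial of degree $m$. The resulting functions are continuous, vanish on $\cU$, and converge to $u_I$ in $C^1(T)$ for every $T$.
\end{proof}

\section{Dual Chains and Boundary Partitions}\label{sec:chains}

In this section we construct $L^2$-bounded substitutes for integration over simplices.

\subsection{Regular Triples}
For $g\in\cT\cup\{\emptyset\}$, let $\cC_j(g)$ be the space of real simplicial $(n-j)$-cochains supported on the simplices $\sigma\supseteq g$ with $\sigma\notin\cN$. We regard $\cC(g)$ as a chain complex, where $\partial$ is $(-1)^j$ times the coboundary on $\cC_j(g)$. Note that $\cC(g)\subseteq\cC(g')$ for $g'\subseteq g$. The \emph{mass} of $c\in\cC_0(g)$ is the sum of its values on the positively oriented $n$-simplices.

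We call the triple \emph{regular} if the following holds for every nonempty $g\in\cT$. Every cycle of positive degree in $\cC(g)$ is a boundary, and $c\in\cC_0(g)$ is a boundary whenever $g\in\cU$ or $c$ has mass zero.

The \emph{star} of a nonempty simplex $f$ is given by
\begin{gather*}
\cT_f=\{\sigma:\sigma\cup f\in\cT\},\qquad \cN_f=\{\sigma:\sigma\cup f\in\cN\},\\
\cU_f=\{\sigma\in\cT_f:\sigma\not\supseteq f\text{ or }\sigma\in\cU\}.
\end{gather*}
It is again a triple, and extension by zero embeds $A^k(\cT_f,\cU_f)$ into $A^k(\cT,\cU)$.

\begin{lemma}\label{lem:regular}
The triple given by $\Omega$ and $\Gamma_T$ is regular. Every star in a regular triple is regular.
\end{lemma}

\begin{proof}
Let $x$ be the barycenter of $g$. The cochains of $\cT$ supported on simplices containing $g$ compute the local cohomology $H^*(\overline\Omega,\overline\Omega\setminus\{x\})$. Those of $\cN$ compute $H^*(\overline{\Gamma_N},\overline{\Gamma_N}\setminus\{x\})$, and $\cC(g)$ is the kernel of the restriction from the first complex onto the second.

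The first cohomology is $\R$ in degree $n$ if $x\in\Omega$, and vanishes otherwise. The second is $\R$ in degree $n-1$ if $x\in\Gamma_N$, and vanishes otherwise. By the long exact sequence, $\cC(g)$ is acyclic if $g\in\cU$. If $g\notin\cU$, its only homology is $\R$ in degree $j=0$. In that case every facet that contains $g$ and is not in $\cN$ is interior. So the mass vanishes on boundaries and detects this homology.

For the star of $f$ and $g\in\cT_f$, the relevant cochains are supported on the $\sigma\supseteq g$ with $\sigma\cup f\in\cT\setminus\cN$. If $f\subseteq g$, this is the complex $\cC(g)$, and $g\in\cU_f$ if and only if $g\in\cU$. Otherwise pick $v\in f\setminus g$. The set of these $\sigma$ is closed under adding and removing $v$, so the complex is acyclic.
\end{proof}

Fix a smooth function $\chi$ that vanishes on $(-\infty,\frac1{2n+2}]$ and is positive elsewhere. Let $\mu$ be the map with barycentric coordinates $\chi(\lambda_v)/\sum_w\chi(\lambda_w)$. It maps every simplex smoothly into itself, with degree one. For a cochain $c$, let $\zeta(c)$ be the pullback along $\mu$ of the Whitney form of $c$. If $c\in\cC(g)$, then $\zeta(c)$ has zero trace on $\cN$ and
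\begin{equation}\label{eq:support}
\zeta(c)=0\quad\text{wherever }\lambda_v<\tfrac1{2n+2}\text{ for some }v\in g.
\end{equation}
For $c\in\cC_j(g)$ we put $\langle c,u\rangle=\int u\wedge\zeta(c)$ if $u$ is a $j$-form, and $\langle c,u\rangle=0$ for other form degrees. Thus $\langle c,1\rangle$ is the mass.

Let $A_g$ consist of the piecewise polynomial forms on the $n$-simplices containing $g$ whose traces agree on common facets and vanish on those facets in $\cU$ that contain $g$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\langle c,\dd u\rangle=\langle\partial c,u\rangle,\qquad c\in\cC(g),\quad u\in A_g .
\end{equation}
Indeed, interior facets containing $g$ cancel, and on every other facet $u$ or $\zeta(c)$ has zero trace.

\subsection{A Compatible Family of Chain Maps}
Let $o$ be an additional vertex. Put $\Sigma_\emptyset=\cT$. For nonempty $f\in\cT$, let $\Sigma_f$ be the cone over $\cT_f$ with apex $o$.

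\begin{lemma}\label{lem:chains}
Let the triple be regular. For $f\in\cT\cup\{\emptyset\}$ there are chain maps $z_f$ from the simplicial chains of $\Sigma_f$ to $\cC(\emptyset)$ such that, for all nonempty $e\in\Sigma_f$:
\begin{enumerate}
\item[(i)] $z_f(e)\in\cC(f\setminus e)$. Moreover, $\zeta(z_f(e))$ is supported in $\omega_f$ if $f\ne\emptyset$, and in $\omega_e$ if $f=\emptyset$.
\item[(ii)] $z_f(e)=0$ if $(f\cup e)\setminus\{o\}\in\cU$.
\item[(iii)] $\sum_{f\setminus e\subseteq f'\subseteq f}(-1)^{|f'|}z_{f'}(e)=0$ if $e\subseteq f$.
\item[(iv)] $z_T(o)$ has mass one for $T\in\cT^n$.
\item[(v)] The coefficients of $z_f(e)$ are $\lesssim1$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
We set $z_f=a\circ b_f$, where $b_f$ maps into the chains of the barycentric subdivision of $\cT$. The simplices of that subdivision are the flags $\sigma_0\subsetneq\dots\subsetneq\sigma_j$.

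We construct the chain map $a$ by induction on $j$, so that the value on a flag lies in $\cC_j(\sigma_0)$ and is zero if $\sigma_j\in\cU$. For $\sigma_0\notin\cU$, let $a(\sigma_0)$ be the unit cochain of a positively oriented $n$-simplex containing $\sigma_0$. Now consider a flag with $j\ge1$ and $\sigma_j\notin\cU$. The value of $a$ on its boundary lies in $\cC_{j-1}(\sigma_0)$. It is a cycle if $j\ge2$, and it has mass zero if $j=1$ and $\sigma_0\notin\cU$. By regularity it has a preimage under $\partial$ in $\cC_j(\sigma_0)$, which we take as the value on the flag.

Next, let $D_f(e)$ be the complex of flags all of whose members $\tau$ satisfy
\[
f\setminus e\subseteq\tau\subseteq(f\cup e)\setminus\{o\},\qquad\text{and}\qquad\tau\cap f\ne\emptyset\ \text{ if }f\ne\emptyset .
\]
It is a cone with apex $(f\cup e)\setminus\{o\}$, hence acyclic, and it grows with $e$. By induction on $|f|$ we construct augmentation-preserving chain maps $b_f$ with $b_f(e)$ supported in $D_f(e)$ and
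\begin{equation}\label{eq:moebius}
\sum_{f\setminus e\subseteq f'\subseteq f}(-1)^{|f'|}b_{f'}(e)=0,\qquad\emptyset\ne e\subseteq f.
\end{equation}

For $e\subseteq f$, we take \eqref{eq:moebius} as the definition of $b_f(e)$. The support condition holds because $D_{f'}(e)\subseteq D_f(e)$ for each term. If $e=\{v\}$, then $b_f(v)=b_{f\setminus\{v\}}(v)$, so the augmentation is preserved. If $|e|\ge2$, let $e'=e\setminus\{v\}$ be a facet of $e$. Split the sum
\[
\sum_{f\setminus e\subseteq f'\subseteq f}(-1)^{|f'|}b_{f'}(e')
\]
according to whether $v\in f'$. The two parts are the sums \eqref{eq:moebius} for the pairs $(f,e')$ and $(f\setminus\{v\},e')$, so both vanish. Applying $\partial$ to \eqref{eq:moebius} therefore gives $\partial b_f(e)=b_f(\partial e)$. We extend $b_f$ to the remaining simplices of $\Sigma_f$ by induction on their dimension, using that $D_f(e)$ is acyclic.

Properties (i)--(iv) follow from the supports of $a$ and $b_f$ and from \eqref{eq:moebius}. For (v), choose every preimage with least Euclidean norm. Each linear system has entries $0,\pm1$ and size $\lesssim1$, and the depth of the recursions is bounded in terms of $n$.
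\end{proof}

\section{Extension onto the Cone}\label{sec:cone}

In this section the triple is regular. We extend forms from each $T\in\cT^n$ to the $(n+1)$-simplex $\widehat T=T\cup\{o\}$.

\subsection{Averaging around a Face}
Let $g\subseteq T$, let $F=\widehat T\setminus g$, and let $z$ be a chain map from the chains of $F$ to $\cC(g)$. By \eqref{eq:stokes}, the operator
\[
W_z\beta=\sum_{\emptyset\ne e\subseteq F}\langle z(e),\beta\rangle\,\phi_e
\]
maps $A_g$ to the Whitney forms on $F$ and commutes with $\dd$. For $g=\emptyset$ we put $I_g[z]=W_z$.

For $g\neq\emptyset$, take a vertex of $g$ as the origin. On $\widehat T\setminus\{\rho=0\}$ define $\Psi=(\xi,\rho,\theta)$ by
\[
\xi=\sum_{v\in g}\lambda_vx_v,\qquad\rho=\sum_{v\in F}\lambda_v,\qquad\theta=(\lambda_v/\rho)_{v\in F}\in F.
\]
The pair $(\xi,\rho)$ ranges over a simplex $\Delta$. The map
\[
\Phi(\xi,\rho,y)=\xi+\rho y
\]
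sends $\Delta\times\sigma$ into $\sigma$ for each simplex $\sigma\supseteq g$. Hence, for $u\in A_g$, the pullback $\Phi^*u$ is a finite sum of products $\alpha\wedge\beta$, with $\alpha$ a polynomial form on $\Delta$ and $\beta\in A_g$. We apply $W_z$ to the second factor and define
\[
I_g[z]u=\Psi^*(\Id\otimes W_z)\Phi^*u .
\]
This operator commutes with $\dd$. It does not depend on the choice of origin, because in general position $\Phi$ is the convex combination $\sum_{v\in g}\lambda_vx_v+\rho y$.

\begin{lemma}\label{lem:poly}
For $u\in A_g$, the form $I_g[z]u$ is polynomial on $\widehat T$. If $u$ is piecewise in $\cP_r^-\Lambda^k$, then $I_g[z]u\in\cP_r^-\Lambda^k(\widehat T)$.
\end{lemma}

\begin{proof}
For $g=\emptyset$ the result is a Whitney form, so let $g\ne\emptyset$. Each differential of $y$ in $\Phi^*u$ carries a factor $\rho$. Therefore
\begin{equation}\label{eq:Re}
\tilde w:=(\Id\otimes W_z)\Phi^*u=\sum_eR_e\wedge\phi_e(\theta),
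\end{equation}
where $R_e$ is a polynomial form on $\Delta$ divisible by $\rho^{\dim e}$. The form $\dd\tilde w$ has the same structure, since it arises from $\dd u$.

Let $h$ be the homotopy operator that contracts with $\partial_\rho$ and integrates in $\rho$ from $0$. Then $\tilde w=\tilde w_0+\dd h\tilde w+h\dd\tilde w$, where $\tilde w_0$ is obtained by setting $\rho$ and $\dd\rho$ to zero. Now $hR_e$ is divisible by $\rho^{\dim e+1}$, and $\Psi^*\phi_e=\rho^{-\dim e-1}\phi_e(\lambda)$. So $\Psi^*h\tilde w$ and $\Psi^*h\dd\tilde w$ are polynomial. Neither $\tilde w_0$ nor $\dd\tilde w_0=(\dd\tilde w)_0$ contains a differential of $\theta$. Hence $\tilde w_0$ is independent of $\theta$, and $\Psi^*\tilde w_0$ is polynomial too.

Let $\kappa$ be centered at the origin. It preserves $A_g$, because the radial field is tangent to all facets containing $g$. The maps $\Phi$ and $\Psi$ relate the radial fields of $\R^n$ and $\widehat T$ to the radial field in the variables $(\xi,\rho)$. Thus $I_g[z]$ commutes with $\kappa$ and with $\dd\kappa+\kappa\dd$. It therefore preserves the degree of homogeneous forms, and by \eqref{eq:trimmed} it preserves $\cP_r^-$.
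\end{proof}

If $g\subseteq f\subseteq T$ and $f\ne\emptyset$, then $z_f$ maps the chains of $F$ into $\cC(g)$ by Lemma~\ref{lem:chains}(i). So $I_g[z_f]$ is defined. For the next estimate, place $o$ at height one above a vertex of $T$ and write
\[
j_s:T\to\widehat T,\qquad j_s(x)=(1-s)x+so.
\]

\begin{lemma}\label{lem:est}
Let $h_T\lesssim1\lesssim h_T$, let $g\subseteq f\subseteq T$ with $f\ne\emptyset$, and let $w=I_g[z_f]u$ for some $u\in A^k(\cT,\cU)$. Then
\[
\big\||w|\circ j_s\big\|_{L^2(T)}+s\big\||\nabla w|\circ j_s\big\|_{L^2(T)}\lesssim\|u\|_{L^2(\omega_f)},\qquad0\le s\le1.
\]
If $g\ne T$, then also
\[
\Big\|\int_0^1|\nabla w|\circ j_s\,ds\Big\|_{L^2(T)}\lesssim\|u\|_{L^2(\omega_f)}.
\]
\end{lemma}

\begin{proof}
For $g=\emptyset$, the form $w$ is a Whitney form with coefficients $\lesssim\|u\|_{L^2(\omega_f)}$. So let $g\neq\emptyset$, and by continuity assume $s>0$. Each coefficient of $R_e$ in \eqref{eq:Re} is $\rho^{\dim e}$ times a sum of integrals
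\[
\int_{T'}u_I(\xi+\rho y)\psi(y)\,dy,\qquad g\subseteq T'\in\cT^n,
\]
where $\|\psi\|_{C^1(T')}\lesssim1$. Let $V$ be the wedge on which the barycentric coordinates of $T'$ belonging to $T'\setminus g$ are nonnegative. By \eqref{eq:support}, $\psi$ extends by zero to a smooth function on $V$. The map $y\mapsto\xi+\rho y$ is a bijection of $V$, so the integral equals
\[
\rho^{-n}\int_Vu_I(y)\,\psi\big((y-\xi)/\rho\big)\,dy .
\]
Derivatives in $\xi$ and $\rho$ therefore cost a factor $\rho^{-1}$ and never fall on $u$. Moreover, $|\nabla^m\Psi^*\phi_e|\lesssim\rho^{-\dim e-m}$ for $m=0,1$.

At the point $j_s(x)$, the coordinate $\rho$ has the value $\rho_s=s+(1-s)\rho(x)$, which is comparable to $s+\rho(x)$. The points at which $u$ is evaluated lie in $\omega_f$ and within distance $C\rho_s$ of $x$, where $C\lesssim1$. Extending $u$ by zero outside $\omega_f$, we get
\begin{equation}\label{eq:pointwise}
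|\nabla^mw|(j_s(x))\lesssim\rho_s^{-n-m}\int_{|y-x|\le C\rho_s}|u(y)|\,dy,\qquad m=0,1.
\end{equation}
If $g=T$, then $\rho_s=s$, and the claim is Young's inequality.

If $g\ne T$, let $\operatorname{d}(\cdot)$ be the distance to the hyperplane of a facet of $T$ that contains $g$. Then $\operatorname{d}(x)\lesssim\rho(x)\le\rho_s$. Hence $\operatorname{d}(x)+\operatorname{d}(y)+|x-y|\lesssim\rho_s$ in the domain of integration in \eqref{eq:pointwise}. It follows that $|w|\circ j_s$, $s|\nabla w|\circ j_s$, and $\int_0^1|\nabla w|\circ j_s\,ds$ are all bounded by a multiple of
\[
\int_{\R^n}\frac{|u(y)|\,dy}{(\operatorname{d}(x)+\operatorname{d}(y)+|x-y|)^n}.
\]
Integrating this kernel parallel to the hyperplane gives at most a multiple of $(\operatorname{d}(x)+\operatorname{d}(y))^{-1}$. Schur's test with the weight $\operatorname{d}^{-1/2}$ thus shows that the integral operator is bounded on $L^2(\R^n)$.
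\end{proof}

\subsection{The Extension Operators}
For $u\in A^k(\cT,\cU)$ and nonempty $f\in\cT$, define a form on the cone over $\cT$ by
\[
E_fu=\sum_{g\subseteq f}(-1)^{|f\setminus g|}I_g[z_f]u\quad\text{on }\widehat T\text{ if }T\supseteq f,
\]
and by $E_fu=0$ on all other $\widehat T$. The sum includes $g=\emptyset$. Let $B_fu$ be the trace of $E_fu$ on $\cT$, and put
\[
Wu=\sum_{e\in\cT}\langle z_\emptyset(e),u\rangle\phi_e .
\]

\begin{theorem}\label{thm:cone}
The operators $W$, $E_f$, and $B_f$ commute with $\dd$. The form $E_fu$ has single-valued traces, and these vanish on the cones over the simplices $\sigma$ with $\sigma\not\supseteq f$ or $\sigma\in\cU$. We have $Wu\in\cP_1^-\Lambda^k(\cT,\cU)$, $B_fu\in A^k(\cT_f,\cU_f)$, and
\begin{equation}\label{eq:bubble}
u=Wu+\sum_{f\ne\emptyset}B_fu .
\end{equation}
If $u$ is piecewise in $\cP_r^-\Lambda^k$ over $\omega_f$, then $E_fu$ and $B_fu$ are piecewise in $\cP_r^-\Lambda^k$. Finally,
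\begin{equation}\label{eq:bubblebound}
\|Wu\|_{L^2(T)}\lesssim\|u\|_{L^2(\omega_T)},\qquad\|B_fu\|_{L^2}\lesssim\|u\|_{L^2(\omega_f)} .
\end{equation}
\end{theorem}

\begin{proof}
Commutativity is clear, and the polynomial degrees are preserved by Lemma~\ref{lem:poly}. Let $v\in f$ and $g\subseteq f\setminus\{v\}$. On the facet $\lambda_v=0$ of $\widehat T$, the Whitney forms with $v\in e$ have zero trace, and $g$ and $g\cup\{v\}$ give the same $\rho$, $\theta$, and $\Phi$. Hence $I_g[z_f]u$ and $I_{g\cup\{v\}}[z_f]u$ have the same trace there. These terms have opposite signs, so $E_fu$ has zero trace on this facet.

If $f\subseteq\sigma\subseteq T$, then the trace of $E_fu$ on the cone over $\sigma$ involves only the chains $z_f(e)$ with $e\subseteq\sigma\cup\{o\}$. So it does not depend on $T$, and it vanishes for $\sigma\in\cU$ by Lemma~\ref{lem:chains}(ii). The same property gives the boundary condition of $Wu$.

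We prove \eqref{eq:bubble} on $T$. Regard $W$ as the term with $f=g=\emptyset$, and collect the terms with a given $g$. If $g\ne T$, their sum depends linearly on the chains
\[
\sum_{g\subseteq f\subseteq T}(-1)^{|f|}z_f(e),\qquad\emptyset\ne e\subseteq T\setminus g .
\]
Grouping the summands by the value of $f\setminus e$ shows that these chains vanish, by Lemma~\ref{lem:chains}(iii). For $g=T$ there is a single term, namely
\begin{equation}\label{eq:top}
j_s^*I_T[z_T]u=\int_T\big(x\mapsto(1-s)x+sy\big)^*u\;\zeta(z_T(o))(y).
\end{equation}
It equals $u$ at $s=0$, by Lemma~\ref{lem:chains}(iv).

All operators commute with dilations of the mesh, so we may assume $h_T=1$ in \eqref{eq:bubblebound}. The bounds then follow from Lemma~\ref{lem:chains} and from Lemma~\ref{lem:est} with $s=0$.
\end{proof}

\section{Smoothing within the Finite Element Space}\label{sec:smooth}

In this section the triple is regular and \emph{normalized}, meaning that $\Cm^{-1}\le h_T\le\Cm$ for all $T\in\cT^n$. Every star can be normalized by a dilation. We write $\|\cdot\|$ for the $L^2$ norm over $\cT$ and put $V^k=\cP_r^-\Lambda^k(\cT,\cU)$ for some $r\ge1$.

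\subsection{Smoothing Operators}
Let $E=\sum_{f\ne\emptyset}E_f$ and $j(x,s)=j_s(x)$. For $0<t\le1$ define
\[
H_tu=-\int_0^t\partial_s\lrcorner\,j^*Eu\;ds,\qquad S_t=\Id-\dd H_t-H_t\dd,\qquad H=H_1 .
\]
By Theorem~\ref{thm:cone}, $H_t$ maps $A^k(\cT,\cU)$ to $A^{k-1}(\cT,\cU)$.

\begin{theorem}\label{thm:smooth}
We have $H_tV^k\subseteq V^{k-1}$ and $S_1=W$. For $u\in A^k(\cT,\cU)$,
\begin{gather}
\|H_tu\|\lesssim t\|u\|,\qquad\|S_tu\|+t\|\dd S_tu\|\lesssim\|u\|,\label{eq:smooth}\\
\|\dd Hu\|+\|H\dd u\|\lesssim\|u\|.\label{eq:singular}
\end{gather}
\end{theorem}

\begin{proof}
For $s<1$, the integrand of $H_tu$ is a multiple of $j_s^*\kappa Eu$, with $\kappa$ centered at $o$. This gives the first claim.

The homotopy formula and \eqref{eq:bubble} give $S_t=W+j_t^*E$. The apex lies on a facet on which $E_fu$ has zero trace, so $S_1=W$. The bounds \eqref{eq:smooth} follow from Lemma~\ref{lem:est}, from \eqref{eq:bubblebound}, and from the inverse inequality for Whitney forms.

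Since $H\dd=\Id-W-\dd H$, it remains to bound $\dd Hu$ on each $T$. The terms with $g\ne T$ are covered by Lemma~\ref{lem:est}. By \eqref{eq:top}, the term with $g=T$ contributes to $Hu$ the form
\[
x\mapsto\int\vartheta(y)\int_0^1\tau^{k-1}(x-y)\lrcorner\,u\big(y+\tau(x-y)\big)\,d\tau\,dy ,
\]
where $\vartheta$ is smooth, has unit integral, and has compact support in $T$. Costabel and McIntosh \cite[Section~3]{CM} proved that this operator is bounded from $L^2$ to $H^1$ on any bounded domain that is star-shaped with respect to a ball containing the support of $\vartheta$. On the reference simplex, $\vartheta$ is a fixed function. We extend $u|_T$ by zero to a ball containing that simplex and apply their result.
\end{proof}

\subsection{From Smoothing to Projections}
The next lemma combines decompositions at all scales into one linear projection.

\begin{lemma}\label{lem:hilbert}
Let $X$ be a real vector space with two inner product norms $|\cdot|_0$ and $|\cdot|_1$, and let $V\subseteq X$ be a finite-dimensional subspace. Suppose that for all $t>0$ and all $p,q\in X$ with $p+q\in V$ there are $p',q'\in V$ with
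\[
p'+q'=p+q,\qquad|p'|_0^2+t^2|q'|_1^2\le C^2\big(|p|_0^2+t^2|q|_1^2\big).
\]
Then there is a linear projection $Q$ of $X$ onto $V$ with $|Qx|_i\le C|x|_i$ for $i=0,1$.
\end{lemma}

\begin{proof}
We denote the dual norms on $V^*$ by the same symbols. For a linear map $N:V\to X$, let $\nu(N)$ be the infimum of $\sum_a|\eta_a|_0|x_a|_0+\sum_b|\eta_b'|_1|x_b'|_1$ over all finite representations
\[
N=\sum_a\eta_a(\cdot)x_a+\sum_b\eta'_b(\cdot)x'_b .
\]
This is a seminorm. We claim that $|\tr N|\le C\nu(N)$ whenever $N$ has range in $V$. Since each term can be rescaled, it suffices to show $|\tr N|\le C\sqrt{PY}$, where
\[
P=\sum_a|x_a|_0^2+\sum_b|x_b'|_1^2,\qquad Y=\sum_a|\eta_a|_0^2+\sum_b|\eta_b'|_1^2 .
\]

By adding terms with zero vectors and arbitrarily small functionals, we may assume that the quadratic forms $\sum\eta_a^2$ and $\sum(\eta_b')^2$ are positive definite. We diagonalize them simultaneously. This gives a basis $v_j$ of $V$ and numbers $t_j>0$ such that the vectors $(\eta_a(v_j))_a$ are orthonormal, and so are the vectors $(t_j\eta_b'(v_j))_b$. The dual basis is
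\[
v_j^*=\sum_a\eta_a(v_j)\eta_a=t_j^2\sum_b\eta_b'(v_j)\eta_b' .
\]
Write $Nv_j=p_j+q_j$ with $p_j=\sum_a\eta_a(v_j)x_a$ and $q_j=\sum_b\eta'_b(v_j)x_b'$. Bessel's inequality gives
\[
\sum_j\big(|p_j|_0^2+t_j^2|q_j|_1^2\big)\le P,\qquad\sum_j\big(|v_j^*|_0^2+t_j^{-2}|v_j^*|_1^2\big)\le Y .
\]
Choose $p_j',q_j'\in V$ by the hypothesis with $t=t_j$. Then $\tr N=\sum_j(v_j^*(p_j')+v_j^*(q_j'))$, and the claim follows from the Cauchy--Schwarz inequality.

By the Hahn--Banach theorem, the trace extends to a functional $\Theta$ on all linear maps $V\to X$ with $|\Theta|\le C\nu$. Define $Qx\in V$ by $\eta(Qx)=\Theta(\eta(\cdot)x)$ for all $\eta\in V^*$. Then $Q$ is the identity on $V$, and $|\eta(Qx)|\le C|\eta|_i|x|_i$ for $i=0,1$.
\end{proof}

\begin{theorem}\label{thm:star}
For every $r\ge1$ there are projections $\Pi$ from $A^k(\cT,\cU)$ onto $\cP_r^-\Lambda^k(\cT,\cU)$ that commute with $\dd$ and satisfy $\|\Pi u\|\lesssim\|u\|$.
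\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem:hilbert} to $V^k\subseteq A^k(\cT,\cU)$ with $|u|_0=\|u\|$ and $|u|_1^2=\|u\|^2+\|\dd u\|^2$. Let $v=p+q\in V^k$ and put $K=\|p\|+t|q|_1$. If $t\ge1$, take $p'=v$ and $q'=0$. If $t<1$, take
\[
p'=H\dd(\Id-S_t)v,\qquad q'=v-p',
\]
which both lie in $V^k$. Put $y=(\Id-S_t)p+H_t\dd q$. Then $\dd y=\dd(\Id-S_t)v$, and $\|y\|\lesssim K$ by \eqref{eq:smooth}. So \eqref{eq:singular} gives $\|p'\|=\|H\dd y\|\lesssim K$. Since $\dd H\dd=\dd-\dd W$, we have
\[
\dd q'=\dd S_tv+\dd Wy=\dd S_tp+S_t\dd q+\dd Wy .
\]
Hence $t\|\dd q'\|\lesssim K$. Also $t\|q'\|\le t(\|p\|+\|q\|+\|p'\|)\lesssim K$. The lemma now gives projections $Q$ onto $V^k$ that are bounded in both norms.

We define
\[
\Pi=W+\dd QH+QH\dd .
\]
This operator has range in $V^k$, and $\dd\Pi=\dd W+\dd QH\dd=\Pi\dd$. On $V^k$ it equals $W+\dd H+H\dd=\Id$, because $H$ preserves the finite element spaces. Finally, Theorem~\ref{thm:smooth} gives
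\[
\|\dd QHu\|\lesssim|Hu|_1\lesssim\|u\|,\qquad\|QH\dd u\|\lesssim\|H\dd u\|\lesssim\|u\|.\qedhere
\]
\end{proof}

\section{Reduction of the Polynomial Degree}\label{sec:reduce}

In this section we show that a bounded number of top degrees can be removed stably, in a way that is compatible with traces and with $\dd$. This step is not needed for trimmed complexes of constant degree.

\subsection{A Graded Decomposition}
Identify a simplex $\sigma$ with $\{\lambda\in\R^\sigma:\lambda\ge0,\ \ell=1\}$, where $\ell=\sum_i\lambda_i$. Let $\cH_s^k$ be the space of $k$-forms on $\R^\sigma$ with homogeneous coefficients of degree $s$. Every $u\in\cP_s\Lambda^k(\sigma)$ is the trace of some $\tilde u\in\cH_s^k$. Its leading part $\lead u$ is the trace of $\tilde u$ on $\{\ell=0\}$, and it vanishes if and only if $\tilde u\in\ell\cH+\dd\ell\wedge\cH$.

Let $\iota_i$ be the contraction with $\partial_i$, and put
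\[
\iota=\sum_i\lambda_i\iota_i,\qquad\delta=\sum_i\lambda_i\partial_i\iota_i,\qquad D=\dd\delta+\delta\dd .
\]
On leading parts, $\iota$ acts as $\kappa$. For a monomial $\lambda^\beta\dd\lambda_a$, with $a\subseteq\sigma$, we have
\begin{equation}\label{eq:D}
D(\lambda^\beta\dd\lambda_a)=\sum_i\beta_i\big(\beta_i-1+1_a(i)\big)\lambda^{\beta-e_i}\dd\lambda_a .
\end{equation}
Direct computation gives $\delta^2=0$, $\delta\iota+\iota\delta=0$, $D\iota-\iota D=\delta$, and, for $u\in\cH_s^k$,
\begin{equation}\label{eq:comm}
\begin{aligned}
\delta(\ell u)&=\ell\delta u+\iota u,&\delta(\dd\ell\wedge u)&=su-\dd\ell\wedge\delta u,\\
D(\ell u)&=\ell Du+(2s+k)u,\qquad&D(\dd\ell\wedge u)&=\dd\ell\wedge Du+\dd u .
\end{aligned}
\end{equation}
The \emph{support} of $\lambda^\beta\dd\lambda_a$ is the face $\{i:\beta_i>0\}\cup a$. The operators $\dd,\iota,\delta,D$ preserve supports, so they commute with restriction to faces.

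Let $k\ge1$. The nonzero eigenvalues of $\ell D$ on $\cH_s^k$ are eigenvalues of $D\ell$ on $\cH_{s-1}^k$. By \eqref{eq:comm} and induction on $s$, all eigenvalues of $D\ell$ are positive. Hence $\cH_s^k=\ker D\oplus\ell\cH_{s-1}^k$. Let $P$ be the projection onto the first summand. For all $k\ge0$ we define
\[
Lu=\delta P(\dd\ell\wedge u),\qquad\cG_s^k=\{w\in\cH_s^k:\iota w=\delta w=Dw=0\}.
\]

\begin{lemma}\label{lem:graded}
For $s\ge2$, the space $\cG_s^k$ is mapped injectively into the forms on $\sigma$, and $\dd$ is injective on its image. We have
\[
\cP_s^-\Lambda^k=\cG_s^k\oplus\cP_{s-1}\Lambda^k,\qquad\cP_{s-1}\Lambda^k=\dd\cG_s^{k-1}\oplus\cP_{s-1}^-\Lambda^k .
\]
In the first sum, the first component of $u$ is $L\tilde u/c$ with $c=c(s,k)\ge s-1$. In the second sum, it is $\dd\iota L\tilde u/((s-1)(s+k-1))$, where now $\tilde u\in\cH^k_{s-1}$.
\end{lemma}

\begin{proof}
The operator $L$ vanishes on $\ell\cH+\dd\ell\wedge\cH$, so it depends only on the leading part. Let $w\in\cG_s^k$. By \eqref{eq:comm},
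\[
P(\dd\ell\wedge w)=\dd\ell\wedge w-\frac{\ell\,\dd w}{2s+k-1}.
\]
Since $\delta\dd w=0$ and $\iota\dd w=(s+k)w$, we get $Lw=cw$ with $c=s-\frac{s+k}{2s+k-1}\ge s-1$. Thus $\lead$ is injective on $\cG_s^k$.

Next let $u\in\cH_{s-1}^{k+1}$, and write $P(\dd\ell\wedge u)=\dd\ell\wedge u-\ell p$. Then
\[
Lu=(s-1)u-\dd\ell\wedge\delta u-\ell\delta p-\iota p .
\]
This form is annihilated by $\delta$ and $D$. So $\iota Lu$ lies in $\cG_s^k$ and has the leading part $(s-1)\kappa\lead u$. Hence $\lead$ maps $\cG_s^k$ bijectively onto the range of $\kappa$, which is the kernel of $\kappa$, in homogeneous degree $s$. All claims now follow from \eqref{eq:trimmed} and the formula for $\dd\kappa+\kappa\dd$.
\end{proof}

\begin{lemma}\label{lem:fock}
Let $T\in\cT^n$ and $s\ge2$. Let $w$ be the first component of $u$ in either sum of Lemma~\ref{lem:graded} on $T$. Let $w'$ arise from $w$ by deleting all monomials whose supports belong to a given set of faces. Then $\|w'\|_{L^2(T)}\lesssim\|u\|_{L^2(T)}$.
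\end{lemma}

\begin{proof}
By affine equivalence we may work on the standard simplex in $\R^{n+1}$. Let $|\cdot|_F$ be the norm in which the forms $\lambda^\beta\dd\lambda_a/\beta!$ are orthonormal. Let $\|\cdot\|_e$ be the norm of $L^2(\R_+^{n+1},e^{-\ell})$. Products of the Laguerre polynomials $L_b$ are orthonormal for the latter. Since $L_b$ has leading term $\pm\lambda^b/b!$, every homogeneous form satisfies $|w|_F\le\|w\|_e$.

Conversely, if $Dw=0$, then $w=e^{-D}w$. By \eqref{eq:D}, the operator $e^{-D}$ acts in each variable by
\[
\lambda^b/b!\mapsto(-1)^bL_b\quad\text{or}\quad\lambda^b/b!\mapsto(-1)^b(L_b-L_{b-1}),
\]
where $L_{-1}=0$. Hence $\|w\|_e\le2^{n+1}|w|_F$ in this case.

With respect to $|\cdot|_F$, the operators $\partial_i$ have norm at most one, and $\iota$ and $\delta$ have norm $\lesssim s$ in the degrees under consideration. We claim that $P$ is uniformly bounded. The adjoint of multiplication by $\ell$ is $\ell^*=\sum_i(\lambda_i\partial_i^2+\partial_i)$, so $\ell^*-D$ has norm at most $n+1$. For $p\in\cH_{s-1}$,
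\[
|\ell p|_F^2=|\ell^*p|_F^2+(2s+n-1)|p|_F^2 .
\]
If $Dq=0$, we conclude that
\[
|\langle q,\ell p\rangle_F|=|\langle(\ell^*-D)q,p\rangle_F|\le\frac{n+1}{\sqrt{2s+n-1}}\,|q|_F|\ell p|_F .
\]
This bounds $P$ for large $s$, and only finitely many other values remain.

The formulas in Lemma~\ref{lem:graded} now give $|w|_F\lesssim|\dd\ell\wedge\tilde u|_F$. Since $Dw'=0$,
\[
\|w'\|_e\lesssim|w'|_F\le|w|_F\lesssim\|\dd\ell\wedge\tilde u\|_e .
\]
The coefficients on both sides have the same degree. By homogeneity, the same inequality holds for the $L^2$ norms of the coefficients over $T$. Finally, $|\dd\ell\wedge\tilde u|=\sqrt{n+1}\,|u|$ pointwise on $T$.
\end{proof}

\subsection{The Reduction Operator}

\begin{theorem}\label{thm:reduce}
There are projections $R$ from $A^k(\cT,\cU)$ onto $\cP\Lambda^k(\cT,\cU)$ that commute with $\dd$ and have the following property. If $u|_T\in\cP^-_{r_T^0+J}\Lambda^k(T)$, then
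\[
\|Ru\|_{L^2(T)}\le C^{J+1}\|u\|_{L^2(T)},\qquad C\lesssim1 .
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:graded}, on every simplex we have a unique finite decomposition
\[
u=u_1+\sum_{s\ge2}(w_s+\dd\eta_s),\qquad u_1\in\cP_1^-\Lambda^k,\quad w_s\in\cG_s^k,\quad\eta_s\in\cG_s^{k-1}.
\]
By uniqueness, $u_1$, $w_s$, and $\eta_s$ have single-valued restrictions to common faces and vanish on $\cU$. Moreover, $u|_T\in\cP\Lambda^k(T)$ if and only if, on $T$, we have $w_s=0$ for $s>r_T^k$ and $\eta_s=0$ for $s>r_T^{k-1}$.

Put $r_\sigma^k=\min_{T\supseteq\sigma}r_T^k$. Define $Ru$ by deleting from $w_s$ the monomials whose support $\sigma$ has $r_\sigma^k<s$, and from $\eta_s$ those with $r_\sigma^{k-1}<s$. Then $Ru\in\cP\Lambda^k(\cT,\cU)$, and $R$ commutes with $\dd$. If $u\in\cP\Lambda^k(\cT,\cU)$ and $r_\sigma^k<s$, then $w_s$ vanishes on some $n$-simplex containing $\sigma$. So it has no monomial with support $\sigma$. The same holds for $\eta_s$, and hence $Ru=u$.

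For $\sigma\subseteq T$ we have $r_\sigma^k\ge r_T^0-J-n$. Under the hypothesis on $u|_T$, only the top $2J+n$ values of $s$ are therefore affected on $T$. We split off these components one at a time from the top and apply Lemma~\ref{lem:fock} to each.
\end{proof}

\section{The Finite Element Projection}\label{sec:proj}

We now assemble the operators of the preceding sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:regular}, the mesh and all its stars are regular triples. For nonempty $f\in\cT$, let $r_f$ be the largest degree of an $n$-simplex that meets $f$. We normalize the star of $f$ by a dilation and apply Theorem~\ref{thm:star}. This gives commuting projections
\[
\Pi_f:A^k(\cT_f,\cU_f)\to\cP^-_{r_f}\Lambda^k(\cT_f,\cU_f)
\]
with $L^2$ norm $\lesssim1$. On $A^k(\cT,\cU)$ we define
\[
\pi_+=W+\sum_{f\ne\emptyset}\Pi_fB_f,\qquad\pi^k=R\,\pi_+ .
\]
Both operators commute with $\dd$, and $\pi^k$ has range in $\cP\Lambda^k(\cT,\cU)$.

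Let $u\in\cP\Lambda^k(\cT,\cU)$. Then $u$ is piecewise in $\cP^-_{r_f}\Lambda^k$ over $\omega_f$, so $\Pi_fB_fu=B_fu$ by Theorem~\ref{thm:cone}. Now \eqref{eq:bubble} gives $\pi_+u=u$, and hence $\pi^ku=u$.

On $T\in\cT^n$, only the terms with $f\subseteq T$ contribute. For these, $\omega_f\subseteq\omega_T$ and $r_f\le r_T^0+J$. Thus \eqref{eq:bubblebound} gives $\|\pi_+u\|_{L^2(T)}\lesssim\|u\|_{L^2(\omega_T)}$, and Theorem~\ref{thm:reduce} gives \eqref{eq:main}.

By Lemma~\ref{lem:density}, $\pi^k$ extends continuously to $L^2\Lambda^k(\Omega)$, and the extension commutes with $\dd$ on $H\Lambda^k(\Omega,\Gamma_T)$.
\end{proof}

\begin{constants}
We may take $C=C_0^{J+1}$ in \eqref{eq:main}, with $C_0$ depending only on $n$ and $\Cm$. The sets $\omega_T$ have bounded overlap, so the global operator norm satisfies a bound of the same form.
\end{constants}

\section{Limits of Degree-Independent Bounds}\label{sec:sharp}

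In this section we prove Theorem~\ref{thm:sharp}.

\subsection{Other Lebesgue Exponents}
We use three classical results. A translation-invariant bilinear form on test functions that is bounded on $L^p\times L^{p'}$ is given by a Fourier multiplier, whose supremum norm is at most the bound \cite{Hormander}. For $n\ge2$ and $p\ne2$, the indicator function of a ball is not such a multiplier \cite{Fefferman}; for $p=1,\infty$ this holds because it is discontinuous. Finally, trigonometric polynomials of degree $N$ satisfy Bernstein's inequality $\|q'\|_p\le N\|q\|_p$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,\textup{(i)}]
Suppose that the norms are bounded along a subsequence. We complexify, and we let $C$ denote constants independent of $r$. Fix $T\in\cT^n$ and take an interior point of $T$ as the origin. Let
\[
w=(\sqrt{\lambda_0},\dots,\sqrt{\lambda_n}):T\to S^n,\qquad w^*=w(0),\qquad b=\prod_i\lambda_i/\lambda_i(0).
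\]
After a linear change of coordinates, the differential of $w$ at $0$ is an isometry. We use it to identify $\R^n$ with the tangent space at $w^*$.

Put $\dd x^I=\dd x^1\wedge\dots\wedge\dd x^k$. For $f\in C_0(\R^n)\cap L^1(\R^n)$, let $q_r$ be the coefficient of $\dd x^I$ on $T$ in $\pi_r(f(r\,\cdot)\dd x^I)$. It is a polynomial of degree at most $r$, and $\|q_r\|_{L^p(T)}\le Cr^{-n/p}\|f\|_p$. For $g\in C_c^\infty(\R^n)$, we define along a fixed free ultrafilter on the subsequence
\[
B(f,g)=\lim_r\int q_r(y/r)g(y)\,dy .
\]

\emph{Step 1.} We show that, for unit vectors $e$ and all $m\ge0$,
\begin{equation}\label{eq:bernstein}
|B(f,\partial_e^mg)|\le C2^m\|f\|_p\|g\|_{p'},
\end{equation}
with $C$ independent of $m$. Substituting $\lambda_i=w_i^2$ turns $bq_r$ into a polynomial $Q_r$ on $S^n$ of degree at most $2(r+n+1)$. The surface measure has density proportional to $\prod\lambda_i^{-1/2}$, which the factor $b$ absorbs. So $\|Q_r\|_{L^p(S^n)}\le C\|q_r\|_{L^p(T)}$.

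Let $Z$ generate the rotations in the plane spanned by $w^*$ and $e$. Bernstein's inequality on its orbits gives
\[
\|Z^mQ_r\|_{L^p(S^n)}\le(2(r+n+1))^m\|Q_r\|_{L^p(S^n)} .
\]
In the coordinate $y=rx$, the field $Z/r$ converges to $\partial_e$ locally uniformly with all derivatives. Likewise, $b$ and the rescaled density of the surface measure converge to one. We test $(Z/r)^mQ_r$ against $g$, integrate by parts on the sphere, and pass to the limit. This gives \eqref{eq:bernstein}.

\emph{Step 2.} For each sign matrix $\varsigma\ne\pm\Id$, the vector $\varsigma w^*$ is not parallel to $w^*$. So for all but finitely many unit vectors $e$, none of these vectors lies in the plane spanned by $w^*$ and $e$. Let $\xi=|\xi|e$ with such an $e$ and $0<|\xi|<2$. For $\epsilon>0$ and $a\in\R^n$, put
\[
f(y)=e^{\mathrm i\xi\cdot y}\prod_{i=1}^n\Big(\frac{\sin\epsilon(y_i-a_i)}{\epsilon(y_i-a_i)}\Big)^2 .
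\]
We show that $B(f,g)=\int fg$ for all $a$, provided that $\epsilon$ is small.

Choose even integers $m$ with $m/r\to|\xi|$, and let
\[
P_r(x)=\frac12\sum_\varsigma\big(\varsigma w(x)\cdot(w^*+\mathrm ie)\big)^m,
\]
where the sum is over all sign matrices. This is even in each $w_i$, so it is a polynomial in $x$ of degree at most $m/2$. Each summand has modulus at most one on $T$. Near $x=0$, the summands with $\varsigma\ne\pm\Id$ decay exponentially. Hence $P_r(y/r)\to e^{\mathrm i\xi\cdot y}$ locally uniformly.

Next, fix $\eta>0$ with $\eta|x|\le1/2$ on $T$, and choose odd integers $N$ with $N\eta/r\to\epsilon$. With $s_i=\eta(x_i-a_i/r)$, put
\[
p_r(x)=b(x)P_r(x)\prod_{i=1}^n\Big(\frac{\sin(N\arcsin s_i)}{Ns_i}\Big)^2\quad\text{on }T,
\]
and $p_r=0$ elsewhere. If $|\xi|/2+2n\epsilon/\eta<1$ and $r$ is large, then $p_r$ is a polynomial of degree less than $r$ on $T$ that vanishes on $\partial T$. So $\pi_r$ fixes $p_r\dd x^I$. The $i$-th factor of the product is bounded by $\min(1,(Ns_i)^{-2})$, and therefore $p_r(\cdot/r)\to f$ in $L^p(\R^n)$. The boundedness of $\pi_r$ now gives $B(f,g)=\int fg$.

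\emph{Step 3.} Translate $f$ and $g$ simultaneously, and average $B$ over all translations with an invariant mean. The resulting form is translation-invariant and satisfies \eqref{eq:bernstein} and the conclusion of Step~2. So it is given by an $L^p$ multiplier $M$. By \eqref{eq:bernstein}, $|\xi\cdot e|^m|M(\xi)|\le C2^m$ almost everywhere, for every $m$ and $e$. Hence $M=0$ for $|\xi|>2$.

The Fourier transform of the function $f$ in Step~2 does not vanish near $\xi$, so $M=1$ near that point. This covers almost every point with $|\xi|<2$. Thus $M$ is the indicator function of a ball, which contradicts Fefferman's theorem.
\end{proof}

\subsection{Unbounded Jumps of the Degree}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\,\textup{(ii)}]
Let $\Omega=\{|x_1|+|x_2|<1\}$ and $\Gamma_T=\emptyset$, and let $T_1,\dots,T_4$ be the triangles in the four quadrants. Use the complex $\cP_1^-$ on $T_1,T_3$ and the complex $\cP_r^-$ on $T_2,T_4$. Suppose that commuting projections $\pi_r$ are bounded along a subsequence.

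Use polar coordinates $(\varrho,\vartheta)$. Let $\psi(\vartheta)$ be smooth and periodic, equal to $1$ near $[0,\pi/2]$ and to $0$ near $[\pi,3\pi/2]$. Let $\chi_\epsilon(\varrho)$ be smooth, supported in $[\epsilon,1/2]$, and equal to $1$ on $[2\epsilon,1/4]$, with $\|\dd\chi_\epsilon\|_{L^2}$ bounded independently of $\epsilon$. Put $v=\chi_\epsilon\dd\psi$. Then $\|v-\dd(\chi_\epsilon\psi)\|_{L^2}$ is bounded independently of $\epsilon$.

The form $v$ is supported in $T_2\cup T_4$, so it is an $L^2$ limit of finite element forms, and $\pi_rv\to v$. For large $r$ in the subsequence, the function $\varphi=\pi_r(\chi_\epsilon\psi)$ therefore satisfies $\|v-\dd\varphi\|_{L^2}\le C_1$, with $C_1$ independent of $\epsilon$.

On $T_1$ and $T_3$, the form $v$ vanishes and $\varphi$ is affine, so $|\dd\varphi|\lesssim C_1$ there. Since $\varphi$ is continuous at the origin, the integral of $\dd\varphi$ over the arc of radius $\varrho$ in $T_2$ is $O(C_1\varrho)$. The integral of $v$ over that arc is $-1$ for $2\epsilon<\varrho<1/4$. By the Cauchy--Schwarz inequality on each arc,
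\[
C_1^2\gtrsim\int_{2\epsilon}^{\varrho_0}\frac{d\varrho}{\varrho},
\]
where $\varrho_0>0$ depends only on $C_1$. This is false for small $\epsilon$.
\end{proof}

\section{Applications}\label{sec:appl}

We close with consequences for the Hodge Laplace equation with mixed boundary conditions. Its continuous theory, including closed ranges and the compact Rellich embedding, is summarized in \cite[Section~7]{Licht}. Below, $C$ depends only on $n$, $\Cm$, and $J$.

\subsection{Approximation and Discrete Poincar\'e Inequalities}
Since $\pi^k$ is a projection, \eqref{eq:main} gives
\[
\|u-\pi^ku\|_{L^2(T)}\le C\inf_{v\in\cP\Lambda^k(\cT,\cU)}\|u-v\|_{L^2(\omega_T)} .
\]
By commutativity, $\dd(u-\pi^ku)$ satisfies the same estimate in terms of $\dd u$.

Let $C_P$ be the Poincar\'e constant of the continuous complex, and let $v\in\cP\Lambda^k(\cT,\cU)$ be orthogonal to the closed finite element forms. Choose $u\in H\Lambda^k(\Omega,\Gamma_T)$ with $\dd u=\dd v$ and $\|u\|_{L^2}\le C_P\|\dd v\|_{L^2}$. Then $\pi^ku-v$ is closed, so
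\[
\|v\|_{L^2}\le\|\pi^ku\|_{L^2}\le CC_P\|\dd v\|_{L^2}.
\]

\subsection{Source Problems and Eigenvalue Problems}
Consider any sequence of meshes and degree distributions for which $\Cm$ and $J$ are bounded. Theorem~\ref{thm:main} supplies the uniformly $L^2$-bounded cochain projections that the abstract theory in \cite[Section~3]{AFW2} requires. Hence the mixed method is stable and quasi-optimal, and the improved estimates of \cite[Theorem~3.11]{AFW2} hold, with constants independent of the degrees.

Suppose in addition that the finite element spaces approximate every $L^2$ form in the limit. By commutativity they then approximate every member of $H\Lambda^k(\Omega,\Gamma_T)$ in the graph norm. So \cite[Theorem~3.19]{AFW2} gives convergence of the discrete eigenvalues and eigenspaces, without spurious modes. This covers the $p$ method on a fixed mesh and $hp$ methods with bounded degree jumps, in every dimension and for every form degree.

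\end{document}
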